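\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\lp}{\tilde\lambda}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{defn}[lem]{Definition}

\begin{document}

\title[Sharp non-uniqueness for hypoviscous Navier--Stokes equations]{Sharp Non-Uniqueness and Failure of the Energy Equality for 2D Hypoviscous Navier--Stokes Equations}
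\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the unforced two-dimensional Navier--Stokes equations with dissipation $(-\Delta)^\theta$, $0\le\theta<1$, and for every $p\ge2$, we find the exact exponent $\sigma$ at which uniqueness from smooth data is lost in $L^p_tC^\sigma_x$. For $\theta<1/2$ the non-unique solutions can be taken continuous and in the Leray--Hopf energy space, and $1/2$ is optimal for bounded solutions. For the Euler equations the construction gives non-conservative $C^\beta$ solutions whose singular times have the least possible Hausdorff dimension.
\end{abstract}

\maketitle

\section{Introduction}

We study the system
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_t v+\dv(v\otimes v)+\nabla P+\nu(-\Delta)^\theta v=0,\\
&\dv v=0
\end{aligned}\right.
\end{equation}
on $[0,T]\times\T^2$, where $\T^2=\R^2/2\pi\Z^2$, $\theta\in[0,1)$ and $\nu\ge0$. In the Euler case $\nu=0$ we put $\theta=0$. Every velocity field below is divergence-free with zero mean. A weak solution is a field $v\in L^2_{t,x}$ that satisfies \eqref{NS} and its initial condition in the sense of distributions. Each smooth datum has a global smooth solution, and we ask how regular a second weak solution with the same datum can be.

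The convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS} led to the proof of the flexible part of Onsager's conjecture, by Isett \cite{Is} in three dimensions (see also \cite{BDSV}) and by Giri and Radu \cite{GR} in two. Buckmaster and Vicol \cite{BV} brought the method to the Navier--Stokes equations. Building on their work, Luo and Qu \cite{LQ} proved an $h$-principle for \eqref{NS} in $C^0_tL^2_x$ for all $\theta<1$. That class is far from the known uniqueness classes, and it gives no control of the dissipation. Three questions arise.

The first is whether the Ladyzhenskaya--Prodi--Serrin criteria are sharp. Cheskidov and Luo \cite{CL} proved this for $L^2_tL^\infty_x$ when $\theta=1$, and the hyperviscous case is treated in \cite{LQZZ}. For $1/2<\theta<1$ the corresponding critical space is $L^{2\theta/(2\theta-1)}_tL^\infty_x$, whose time exponent is larger than $2$.

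The second concerns the energy space $L^\infty_tL^2_x\cap L^2_tH^\theta_x$. Must a solution in this space satisfy the energy equality, and must it vanish if its datum does? In three dimensions, convex integration reached this space for $\theta<1/5$ in \cite{CDD} and for $\theta<1/3$ in \cite{DR}. For the 3D Euler equations, solutions in $C^0_tH^{1/2-}_x$ were built in \cite{BMNV,NV}. Non-uniqueness of Leray--Hopf solutions has also been obtained from singular forces \cite{AC,MS} and from singular data \cite{HWY}. These results do not address the unforced problem with smooth data.

The third is how small the set of singular times can be. De Rosa and Haffter \cite{DH} showed that for a non-conservative $C^\beta$ solution of the Euler equations, $0<\beta<1/3$, this set has Hausdorff dimension at least $\frac{2\beta}{1-\beta}$. They conjectured that the bound is sharp, and constructed examples with dimension at most $\frac12+\frac{\beta}{1-\beta}+\eps$. See \cite{BHP} for a hypoviscous version.

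All three questions are addressed by the following $h$-principle. Write $\beta_+=\max\{\beta,0\}$.

\begin{thm}\label{thm:main}
Let $\theta\in[0,1)$ and $-1<\beta<\min\{\frac13,1-2\theta\}$. Let $u$ be a smooth velocity field on $[0,T]\times\T^2$ and let $\eps_*>0$. Then \eqref{NS} has a weak solution $v$ with datum $u(0)$ such that:
\begin{enumerate}
\item[(a)] $\sup_t\|v(t)-u(t)\|_{H^{-1}}\le\eps_*$, and $v(t)=u(t)$ whenever $u$ solves \eqref{NS} on $[t-\eps_*,t]\cap[0,T]$;
\item[(b)] $v\in C^0_tC^\beta_x$ if $\beta\ge0$, and in all cases
\begin{equation}\label{range}
v\in L^p_tC^\sigma_x\qquad\text{whenever}\quad 1\le p<\infty,\quad 0\le\sigma<\beta+\frac{1-\beta-2\beta_+}{p};
\end{equation}
\item[(c)] $v$ is smooth outside a closed set of times of Hausdorff dimension at most $\frac{2\beta_+}{1-\beta}$.
\end{enumerate}
\end{thm}

For example, if $\theta<1/2$, the choice $\beta=0$ gives one continuous solution that lies in $L^p_tC^{1/p-}_x$ for all $p\in[1,\infty)$ and whose singular times have dimension zero. Optimizing \eqref{range} in $\beta$ leads to the exponent
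\begin{equation}\label{sigmastar}
\sigma_*(p,\theta)=\begin{cases}
1/p, & \theta<1/2,\quad p\le3,\\
1/3, & \theta\le1/3,\quad p>3,\\
1-2\theta+(6\theta-2)/p, & 1/3<\theta<1/2,\quad p>3,\\
1-2\theta+2\theta/p, & 1/2\le\theta<1.
\end{cases}
\end{equation}
This is the true threshold in each of the four regimes.

\begin{thm}\label{thm:sharp}
Let $\theta\in[0,1)$, $p\in[2,\infty]$, $\sigma\in[0,1)$, and fix any smooth datum.
\begin{enumerate}
\item[(a)] If $\sigma<\sigma_*(p,\theta)$, there are infinitely many weak solutions in $L^p_tC^\sigma_x$ with this datum.
\item[(b)] If $\sigma>\sigma_*(p,\theta)$, the smooth solution is the only one.
\end{enumerate}
\end{thm}

In particular, for $1/2<\theta<1$ uniqueness fails in $L^p_tL^\infty_x$ for every $p<\frac{2\theta}{2\theta-1}$. For the second question, set
\[
F(t)=\frac12\|v(t)\|_{L^2}^2+\nu\int_0^t\|(-\Delta)^{\theta/2}v\|_{L^2}^2\,ds .
\]

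\begin{cor}\label{cor:energy}
Let $\nu>0$, $0<\theta<1$, $0\le\beta<1/3$, and let $X=C^0_tC^\beta_x\cap L^2_tH^\theta_x$.
\begin{enumerate}
\item[(a)] If $2\theta+\beta<1$, then $X$ contains nonzero weak solutions with compact temporal support. It also contains a weak solution with $F(t)<F(0)$ for all $t>0$.
\item[(b)] If $2\theta+\beta\ge1$, then $F$ is constant for every weak solution in $X$.
\end{enumerate}
\end{cor}

The second solution in (a) is a Leray--Hopf solution, in the sense of the energy inequality from the initial time, for which that inequality is strict. When $\beta=0$, part (b) holds with boundedness in place of continuity. Finally, the conjecture of \cite{DH} is true.

\begin{cor}\label{cor:dim}
For every $0<\beta<1/3$, the Euler equations have a non-conservative weak solution in $C^0_tC^\beta_x$ whose set of singular times has Hausdorff dimension exactly $\frac{2\beta}{1-\beta}$.
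\end{cor}

Planar solutions are also solutions on $\T^d$, and our uniqueness proofs do not use the dimension. So both corollaries, and Theorem \ref{thm:sharp} for the zero datum, hold for every $d\ge2$. We do not treat the borderline $\sigma=\sigma_*$. For $\theta\ge1/2$ we do not claim that our solutions have bounded energy, so Theorem \ref{thm:main} does not contain the result of \cite{LQ} in that range. We also leave open the energy equality for unbounded solutions when $1/2\le\theta<1$.

Let us describe the proof. Our approximations solve \eqref{NS} exactly except for finitely many jumps in time. A jump at frequency $\lambda$ is removed by shear waves of a higher frequency $\lp$, which live for about $(\lp/\lambda)^{1-\beta}$ turnover times of the new scale. In the usual schemes each of these turnover times leaves an error for the next step, and this limits the concentration in time. Here the waves solve the full nonlinear equation to arbitrarily high order. A significant error appears only while they are switched on or off, which takes about $(\lp/\lambda)^{2\beta_+}$ turnover times. This count yields the exponents in Theorem \ref{thm:main}.

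Several ingredients are borrowed. Gluing of exact solutions comes from \cite{Is}, and its use to confine the singular times from \cite{BCV,CL}. Separating the wave directions in time, and reducing the resulting error by a finite inner iteration, are ideas of \cite{CL,GR}. High order expansions for large oscillations in incompressible flow were studied by Cheverry \cite{Ch}. The uniqueness proofs in the appendix use the commutator estimates of \cite{CET,CCFS} and a splitting at the dissipation scale in the spirit of \cite{CS}.

\section{Iteration Lemma}

We write $\|\cdot\|$ for the supremum norm in space. For a velocity field $v$, let $\omega[v]=\curl v$ and $\psi[v]=\Delta^{-1}\omega[v]$, so that $v=\nabla^\perp\psi[v]$. A smooth field solves \eqref{NS} exactly when its residual
\[
\cN(v)=\partial_t\omega[v]+v\cdot\nabla\omega[v]+\nu(-\Delta)^\theta\omega[v]
\]
vanishes.

Fix $\beta$ as in Theorem \ref{thm:main}. We call $\gamma>0$ admissible if
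\begin{equation}\label{gamma}
\gamma\le\tfrac1{100},\qquad 10\gamma<\min\{1-\beta-2\beta_+,\,1-|\beta|\},\qquad 2\theta(1+\gamma)<1-\beta .
\end{equation}
All small $\gamma$ are admissible. Put $M=\lceil7/\gamma^2\rceil$, and attach to a frequency $\lambda$ the numbers
\begin{equation}\label{param}
\rho=\lambda^\gamma,\qquad \eta=\lambda^{\gamma^2},\qquad \lp=5\lceil\lambda\rho\rceil,\qquad J(\lambda)=\lambda^{-1-\beta}\rho^{-2\beta_+}\eta^{-5}.
\end{equation}
Constants may depend on $\theta,\beta,\gamma$, but not on $\lambda$ or on $\nu\in[0,1]$. For large $\lambda$, any fixed positive power of $\eta$ absorbs constants and powers of $\log\lambda$.

\begin{defn}
A \emph{broken solution} is a right-continuous field $v$ on $[0,\infty)$ obtained by concatenating finitely many smooth solutions of \eqref{NS}. Each jump time $t_i>0$ carries a frequency $\lambda_i$ such that
\begin{gather}
\|\nabla^m\omega[v](t_i\pm)\|\le\lambda_i^{1-\beta+m}\qquad(0\le m\le M),\label{J1}\\
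\|\psi[v(t_i+)-v(t_i-)]\|\le J(\lambda_i),\label{J2}
\end{gather}
and the \emph{windows} $[t_i,t_i+\lambda_i^{\beta-1}]$ are pairwise disjoint.
\end{defn}

\begin{lem}\label{lem:iter}
For each admissible $\gamma$ there is $\lambda_*(\gamma)$ with the following property. Let $\nu\le1$, and let $v$ be a broken solution having a jump with frequency $\lambda\ge\lambda_*(\gamma)$ and window $W$. Then there is a broken solution $\bar v$ in which this jump is replaced by finitely many jumps, with frequencies $\lambda_i\ge\lp$ and windows contained in $W$, such that
\begin{gather}
\sum_i\lambda_i^{-\alpha}\le\tfrac12\lambda^{-\alpha}\qquad\text{for all }\alpha\ge2\beta_++8\gamma,\label{count}\\
\sup_t\|\bar v-v\|_{C^\sigma}\le\eta^{-1}\lp^{\sigma-\beta}\quad(0\le\sigma\le1),\qquad
\sup_t\|\psi[\bar v-v]\|\le\eta^{-1}\lambda^{-1-\beta}.\label{incr}
\end{gather}
Moreover, $\bar v$ differs from $v$ only between the first and the last new jump, and there
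\begin{equation}\label{high}
\|\nabla^m\omega[\bar v]\|\le C_m\eta^{-1}\lp^{1-\beta+m}\qquad\text{for all }m\ge0 .
\end{equation}
\end{lem}

We first deduce the main results, using also the two standard estimates of Section \ref{sec:moll}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1. The first approximation.} Fix an admissible $\gamma$ and a large $\lambda$. Put $A=\lambda^{\beta_+}\rho$ and $u_A(t)=A^{-1}u(t/A)$. This rescaling replaces $\nu$ by $\nu/A\le1$, and for the new viscosity $\|\cN(u_A)\|\le C_uA^{-2}$. We work with the new viscosity and undo the rescaling at the end.

At each time $t_i=2i\lambda^{\beta-1}\in[0,AT]$, start the smooth solution with datum $u_A(t_i)$ and follow it until $t_{i+1}$. The last piece is followed for all time. Call the result $v_0$. Lemma \ref{lem:exact}, with $\kappa=\lambda$ and $\Omega=C_u$, gives \eqref{J1}. By Lemma \ref{lem:stab},
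\begin{equation}\label{start}
\|\psi[v_0-u_A]\|\le C_u\eta\lambda^{\beta-1}A^{-2}+\lambda^{-6}\le J(\lambda)\qquad\text{on }[0,AT].
\end{equation}
So $v_0$ is a broken solution with all frequencies equal to $\lambda$. Times $t_i$ at which $v_0$ is continuous are not counted as jumps.

\emph{Step 2. The iteration.} We obtain $v_{q+1}$ by applying Lemma \ref{lem:iter} to every jump of $v_q$. The least frequency is raised at least to the power $1+\gamma$ each time.

After finitely many steps we may replace $\gamma$ by $\gamma/2$. Indeed, this only weakens \eqref{J2}, and the frequencies eventually exceed $\lambda_*(\gamma/2)$. It remains to check \eqref{J1} for the larger value of $M$. By \eqref{high}, all pieces created from some step on satisfy it at every jump that ever borders them. The finitely many older pieces are smooth, so they satisfy it once the frequencies are large.

We halve $\gamma$ infinitely often in this way, and denote by $\gamma_q$ its value at step $q$. We may assume $\lambda_*(\gamma)$ so large that $\sum_{j\ge0}\lambda_*(\gamma)^{-\gamma^2(1+\gamma)^j}\le\gamma$. If $\eta_q$ is the least value of $\eta$ among the jumps of $v_q$, it follows that
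\begin{equation}\label{etasum}
\sum_q\eta_q^{-1}\le1 .
\end{equation}
Let $N_q(\alpha)=\sum\lambda_i^{-\alpha}$, the sum being over the jumps of $v_q$. Since $\gamma_q\to0$, \eqref{count} shows that
\begin{equation}\label{decay}
N_{q+1}(\alpha)\le\tfrac12N_q(\alpha)\qquad\text{for each }\alpha>2\beta_+\text{ and all large }q .
\end{equation}

\emph{Step 3. The limit.} Let $(p,\sigma)$ be as in \eqref{range}. We may assume $\sigma\ge\beta$. Choose $\alpha$ with $2\beta_+<\alpha<1-\beta-p(\sigma-\beta)$. By \eqref{incr}, for large $q$,
\begin{equation}\label{Lp}
\int\|v_{q+1}-v_q\|_{C^\sigma}^p\,dt\le C_p\sum_i\lambda_i^{\beta-1+(1+\gamma_q)p(\sigma-\beta)}\le C_pN_q(\alpha).
\end{equation}
Hence $v_q$ converges to a field $v$ in all the spaces \eqref{range}. These include $L^2_tC^0_x$.

Against a fixed test function, $v_q$ satisfies the weak formulation up to the sum of its jumps. This sum is $O(N_q(1+\beta))$ by \eqref{J2}, and it tends to zero because $1+\beta>2\beta_+$. Thus $v$ is a weak solution. If $\beta\ge0$, then \eqref{incr} and \eqref{etasum} give uniform convergence in $C^\beta$. So $v$ is right-continuous in $C^\beta$ and has left limits, and the equation excludes jumps. This proves (b).

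Let $\Sigma_q$ be the union of the windows of $v_q$. These compact sets decrease, and $v=v_q$ is smooth off $\Sigma_q$. By \eqref{decay}, $\bigcap_q\Sigma_q$ has zero $D$-dimensional Hausdorff measure whenever $(1-\beta)D>2\beta_+$. This proves (c).

By \eqref{incr}, \eqref{start} and \eqref{etasum}, $\|\psi[v-u_A]\|\le2\lambda^{-1-\beta}$. Undoing the rescaling multiplies this by $A$, and $A\lambda^{-1-\beta}\to0$ as $\lambda\to\infty$ by \eqref{gamma}. Finally, let $t\in[t_i,t_{i+1})$ and suppose that $u_A$ is a solution on $[\max\{t_{i-1},0\},t]$. Then there is no jump at $t_i$, and $v(t)=v_0(t)=u_A(t)$. This proves (a) for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(a) and Corollaries \ref{cor:energy}(a) and \ref{cor:dim}]
The supremum over $\beta$ of the upper bound in \eqref{range} is $\sigma_*(p,\theta)$. For $p=\infty$ we use $C^0_tC^\beta_x$ instead. Applying Theorem \ref{thm:main} to fields $u$ with the same datum and mutually distant values $u(T)$ gives Theorem \ref{thm:sharp}(a).

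If $u\ne0$ is compactly supported in $(0,T)$ and $\eps_*$ is small, then $v$ is nonzero and compactly supported in $(0,T)$. We extend it by zero. For $\nu=0$, Theorem \ref{thm:main}(c) and the lower bound of \cite{DH} stated above give Corollary \ref{cor:dim}.

If $2\theta+\beta<1$ and $\beta\ge0$, then \eqref{range} allows $p=2$ and some $\sigma>\theta$. Hence $v\in X$. Choose the initial $\gamma$ so small that \eqref{decay} and \eqref{Lp} hold for this pair $(p,\sigma)$ from $q=0$ on. Then $\|v\|_{L^2_tH^\theta_x}$ is bounded above, and $\sup_t\|v(t)\|_{L^2}$ is bounded below, uniformly in $\nu\in(0,1]$. So $\max F>F(T)$ for small $\nu$. If $t_0$ is the last time at which $F$ attains its maximum, then $v(t_0+\cdot)$ satisfies the strict energy inequality at all positive times. The scaling $v\mapsto Av(At)$ transfers this example to any $\nu>0$.
\end{proof}

Sections \ref{sec:moll}--\ref{sec:jumps} contain the proof of Lemma \ref{lem:iter}.

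\section{Mollification}\label{sec:moll}

Throughout, $K$ denotes a Fourier multiplier whose symbol is smooth away from the origin and homogeneous of degree zero, and which annihilates constants. A Littlewood--Paley decomposition gives
\begin{equation}\label{log}
\|Kf\|\ls\log\kappa\,\|f\|+\kappa^{-1}\|\nabla f\|\qquad(\kappa\ge2).
\end{equation}

\begin{lem}\label{lem:exact}
Let $v$ be a smooth solution whose vorticity satisfies $\|\omega(0)\|\le\Omega$ and $\|\nabla\omega(0)\|\le\Omega\kappa$, where $\kappa\ge2$. For $0\le t\le c(\Omega\log\kappa)^{-1}$ one has $\|\nabla v(t)\|\ls\Omega\log\kappa$. If also $\|\nabla^j\omega(0)\|\le L\Omega\kappa^j$ for $j\le m$, then $\|\nabla^m\omega(t)\|\le C_{m,L}\Omega\kappa^m$ on the same interval.
\end{lem}

\begin{proof}
Let $X_j=\|\nabla^j\omega\|/(\Omega\kappa^j)$. The maximum principle gives $X_0\le1$. Applied to the differentiated equation, together with \eqref{log}, it gives
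\[
X_m(t)\le C_mX_m(0)+C_m\Omega\int_0^t\sum_{j=1}^m(X_{j-1}\log\kappa+X_j)X_{m+1-j}\,ds .
\]
For $m=1$, a continuity argument bounds $X_1$ if $c$ is small. For $m\ge2$ the inequality is linear in $X_m$, and we use induction and Gronwall's lemma.
\end{proof}

For a velocity field $U$ and a function $\zeta$, set $\cL_U\zeta=2\Delta^{-1}\partial_i\partial_j(\zeta\,\partial_iU^j)$. From $\dv U=0$ and $\Delta U=\nabla^\perp\omega[U]$ one computes
\begin{equation}\label{lin}
U\cdot\nabla\Delta\zeta+\nabla^\perp\zeta\cdot\nabla\omega[U]=\Delta\big(U\cdot\nabla\zeta-\cL_U\zeta\big).
\end{equation}

\begin{lem}\label{lem:stab}
Let $\lambda$ be large, and let $v_1,v_2$ be smooth fields on $[0,t]$ with $\|\nabla v_i\|\le\min\{t^{-1},\lambda^3\}$. Put $\zeta=\psi[v_1-v_2]$ and $f=\Delta^{-1}(\cN(v_1)-\cN(v_2))$. Then
\[
\|\zeta(t)\|\le\eta\Big(\|\zeta(0)\|+\int_0^t\|f\|\,ds\Big)+\lambda^{-6}.
\]
\end{lem}

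\begin{proof}
By \eqref{lin} with $U=(v_1+v_2)/2$,
\[
\partial_t\zeta+U\cdot\nabla\zeta+\nu(-\Delta)^\theta\zeta=\cL_U\zeta+f .
\]
Let $r=40/\gamma^2$. The dissipation does not increase the $L^r$ norm, and $\|\cL_U\zeta\|_{L^r}\ls\|\nabla U\|\,\|\zeta\|_{L^r}$. Hence $\|\zeta(t)\|_{L^r}\ls\|\zeta(0)\|+\int_0^t\|f\|$. Averaging over discs of radius $\lambda^{-10}$ gives $\|\zeta\|\ls\eta^{1/2}\|\zeta\|_{L^r}+\lambda^{-10}\|\nabla\zeta\|$. Since $\|\nabla\zeta\|\ls\lambda^3$, the claim follows.
\end{proof}

Now consider the jump in Lemma \ref{lem:iter}. Translate it to $t=0$ and write $v^\pm=v(0\pm)$. Put
\[
\mu=\lambda\eta,\qquad \ell=\eta^{-1}\lambda^{\beta-1},\qquad T_*=3M\ell .
\]
Let $S$ be a smooth Fourier cutoff whose symbol equals $1$ up to frequency $\mu$ and vanishes beyond $2\mu$. Since $\eta^{-M}\le\lambda^{-7}$, \eqref{J1} implies
\begin{equation}\label{mollerr}
\|\psi[v^\pm-Sv^\pm]\|\le\lambda^{-6}.
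\end{equation}
Let $U$ be the smooth solution with $U(0)=Sv^+$. Because $T_*\lambda^{1-\beta}\log\lambda\to0$, the two lemmas apply on $[0,T_*]$. They give
\begin{gather}
\|\nabla^m\omega[U]\|\le C_m\lambda^{1-\beta}\mu^m\quad(m\ge0),\qquad
\|\nabla^m\omega[v]\|\ls\lambda^{1-\beta+m}\quad(m\le M),\label{Ubound}\\
\|\nabla U\|+\|\nabla v\|\ls\lambda^{1-\beta}\log\lambda,\qquad \|\psi[U-v]\|\le\lambda^{-5}.\label{Uv}
\end{gather}
Our task is to pass from $Sv^-$ at time $0$ to $U(T_*)$ at time $T_*$.

\section{Oscillatory Shear Flow of Arbitrary Order}

In this section and the next we use the variables $y=\mu x$ and $s=\lambda^{1-\beta}t$. Velocities are measured in the unit $\lambda^{1-\beta}\mu^{-1}$ and stream functions in the unit $\lambda^{1-\beta}\mu^{-2}$. We keep the notation $U$ and $\cN$. The torus now has side $2\pi\mu$, and the viscosity is $\nu_1=\nu\mu^{2\theta}\lambda^{\beta-1}$. Set
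\[
\tau=\eta^{-1},\qquad \eps=\mu/\lp,\qquad D=\partial_s+U\cdot\nabla,\qquad \cT=\Delta^{-1}\curl\dv .
\]
The time interval is $[0,3M\tau]$. By \eqref{gamma}, for large $\lambda$,
\begin{equation}\label{small}
\eps\le\tau,\qquad \nu_1\le\nu_1\eps^{-2\theta}\le1 .
\end{equation}

A \emph{profile} is a function $f(s,y,\xi)$ that is a trigonometric polynomial in $\xi$, of degree bounded independently of $\lambda$. Its mean in $\xi$ is $\langle f\rangle$, and $\nabla$ acts on $y$ only. We write $f\preceq d$ if
\[
\sup_s\|f(s)\|_{C^m_{y,\xi}}\le C_m(\log\lambda)^{C_m}d\qquad\text{for every }m .
\]
No time derivatives are involved. By \eqref{log} and \eqref{Ubound}, $\nabla U\preceq1$. The field $U$ itself may be large.

\begin{lem}\label{lem:calc}
If $f\preceq d$, then $Kf$, $(-\Delta)^\theta f$ and $[U\cdot\nabla,K]f$ are all $\preceq d$. If $f(s_0)\preceq d_0$ and $Df\preceq d_1$ on an interval containing $s_0$, then $f\preceq d_0+\tau d_1$ there.
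\end{lem}

\begin{proof}
The first two bounds follow from \eqref{log} and from $\|(-\Delta)^\theta f\|\ls\|f\|_{C^2}$. Let $K_j$ be the kernel on $\R^2$ of the part of $K$ at frequency $2^j$. Only $2^j\gtrsim\mu^{-1}$ occurs. The corresponding part of the commutator is
\[
\int K_j(y')\,\big(U(y)-U(y-y')\big)\cdot\nabla f(y-y')\,dy' .
\]
It is $O(2^{-j}\|\nabla U\|\,\|\nabla f\|)$. After an integration by parts it is also $O(\|\nabla U\|\,\|f\|)$. Sum the first bound over $j\ge0$ and the second over $j<0$. Derivatives are handled by Leibniz's rule. The last assertion follows by differentiating the transport equation, since $\tau\|\nabla U\|\le1$.
\end{proof}

For a phase $\phi(s,y)$, write $f^\phi(s,y)=f(s,y,\phi/\eps)$. The next proposition provides a wave that solves the equation, up to a negligible error, wherever its cutoff is constant.

\begin{prop}\label{prop:wave}
Let $I=[s_0,s_0+\tau]\subset[0,3M\tau]$, and let $\chi:I\to[0,1]$ be smooth. Let $k$ be a unit vector with $5k\in\Z^2$, and let $0<a\le1$. Suppose that $\zeta_0(y)$ has zero mean and that $b(s,y)$ and $\zeta_0$ satisfy
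\[
Db=0,\qquad b\preceq a,\qquad \zeta_0\preceq a^2\tau .
\]
Then there are a zero-mean function $\zeta$ with $\zeta(s_0)=\zeta_0$, a phase $\phi$ with $\phi-k\cdot y$ periodic, and a profile $g$, such that
\begin{gather}
\zeta\preceq a^2\tau,\qquad g\preceq a,\qquad \nabla\phi\preceq1,\label{w1}\\
D\zeta+\chi^2\,\cT(b^2k^\perp\otimes k^\perp)\preceq a^2\tau,\label{w2}
\end{gather}
and the field $\tilde v=U+\nabla^\perp(\zeta+\eps\chi g^\phi)$ satisfies
\begin{equation}\label{w3}
\cN(\tilde v)=\chi'\,\Delta(\eps g^\phi)+\cE,\qquad \|\cE\|\le\lambda^{-11}.
\end{equation}
The constants do not depend on $\chi$.
\end{prop}

\begin{proof}
Note that $g^\phi$ is periodic, because $k\cdot y/\eps=\lp k\cdot x$ and $\lp k\in\Z^2$. Put $N=2M+1$.

\emph{Step 1. The profile system.} Let $\nabla_\eps=\eps\nabla+\nabla\phi\,\partial_\xi$ and $\Delta_\eps=\nabla_\eps\cdot\nabla_\eps$. Then $\eps\nabla f^\phi=(\nabla_\eps f)^\phi$. On profiles with $\langle f\rangle=0$ we have $\Delta_\eps=(1+E)\partial_\xi^2$, where
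\[
E=(|\nabla\phi|^2-1)+\eps(2\nabla\phi\cdot\nabla+\Delta\phi)\partial_\xi^{-1}+\eps^2\Delta\partial_\xi^{-2}.
\]
Our substitutes for $\Delta_\eps^{-1}$ and $(-\Delta_\eps)^\theta$ are
\[
G=\partial_\xi^{-2}\sum_{j=0}^{N-1}(-E)^j,\qquad Q=|\partial_\xi|^{2\theta}\sum_{j=0}^{N-1}\binom{\theta}{j}E^j .
\]
Let $\phi_0$ solve $D\phi_0=0$ with $\phi_0(s_0)=k\cdot y$. From $D\nabla\phi_0=-(\nabla U)^T\nabla\phi_0$ we get $\nabla\phi_0-k\preceq\tau$.

The unknowns are two functions $\zeta,\varphi$ of $(s,y)$ and a profile $h$ with $\langle h\rangle=0$. In terms of them, put
\[
\phi=\phi_0+\varphi,\qquad z=\nabla^\perp\zeta,\qquad g=Gh,\qquad w=\nabla_\eps^\perp g,\qquad H=\Delta_\eps g=h-(-E)^Nh .
\]
Since $\nabla^\perp\phi\cdot\nabla\phi=0$, the self-interaction
\[
B:=\eps^{-1}w\cdot\nabla_\eps H=\partial_\xi g\,\nabla^\perp\phi\cdot\nabla H+\partial_\xi H\,\nabla^\perp g\cdot\nabla\phi+\eps\nabla^\perp g\cdot\nabla H
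\]
contains no negative power of $\eps$. Consider the system
\begin{equation}\label{system}
\left\{\begin{aligned}
D\zeta&=\cL_U\zeta-\nu_1(-\Delta)^\theta\zeta-\cT\big(z\otimes z+\chi^2\langle w\otimes w\rangle\big),\\
D\varphi&=-z\cdot\nabla\phi,\\
Dh&=-z\cdot\nabla h-\eps w\cdot\nabla\omega[U+z]-\chi\big(B-\langle B\rangle\big)-\nu_1\eps^{-2\theta}Qh,
\end{aligned}\right.
\end{equation}
with $(\zeta,\varphi,h)=(\zeta_0,0,-\sqrt2\,b\sin\xi)$ at $s=s_0$.

\emph{Step 2. An approximate solution.} The system loses derivatives, so we make only finitely many Picard iterations. In the unknown $Z=(\zeta/a^2,\varphi,h/a)$ it reads $DZ=\cF(s,Z)$. Here $\cF$ is a finite sum of multilinear expressions. They are built from derivatives, multipliers in $\xi$, operators of type $K$, and $(-\Delta)^\theta$. By \eqref{small} and $a\le1$, all coefficients are $\preceq1$. Lemma \ref{lem:calc} therefore shows that
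\[
Z,Z'\preceq1,\quad Z-Z'\preceq d\qquad\Longrightarrow\qquad \cF(Z)\preceq1,\quad \cF(Z)-\cF(Z')\preceq d .
\]
Define $DZ_0=0$ and $DZ_{j+1}=\cF(Z_j)$, always with the given data at $s_0$. The zero-mean conditions on $\zeta$ and $h$ are preserved. By induction, $Z_{j+1}-Z_j\preceq\tau^{j+1}$. We take $Z=Z_N$, so that
\begin{equation}\label{picard}
Z-Z_0\preceq\tau,\qquad DZ\preceq1,\qquad DZ-\cF(Z)\preceq\tau^N .
\end{equation}
In particular $\nabla\phi-k\preceq\tau$, so each application of $E$ gains a factor $\tau$. This gives \eqref{w1} and
\[
w-\sqrt2\,b\cos\xi\;k^\perp\preceq a\tau,\qquad \langle w\otimes w\rangle-b^2k^\perp\otimes k^\perp\preceq a^2\tau .
\]
Now \eqref{w2} follows from the first line of \eqref{system} and from \eqref{picard}.

\emph{Step 3. The residual.} Let $V=U+z$. Then $\tilde v=V+\chi w^\phi$ has vorticity $\omega[V]+\eps^{-1}\chi H^\phi$. Hence $\cE=\cN(\tilde v)-\eps^{-1}\chi'H^\phi$ is given by
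\begin{equation}\label{residual}
\begin{aligned}
\cE={}&\cN(V)+\eps^{-1}\chi^2\langle B\rangle+\eps^{-2}\chi\,(D\varphi+z\cdot\nabla\phi)(\partial_\xi H)^\phi\\
&+\eps^{-1}\chi\Big[\Big(DH+z\cdot\nabla H+\eps w\cdot\nabla\omega[V]+\chi(B-\langle B\rangle)\Big)^\phi+\nu_1(-\Delta)^\theta H^\phi\Big].
\end{aligned}
\end{equation}
The two components of $\nabla_\eps$ commute, so $\eps B=\nabla_\eps^\perp\cdot(\nabla_\eps\cdot(w\otimes w))$. Also $\langle\nabla_\eps f\rangle=\eps\nabla\langle f\rangle$. Thus $\eps^{-1}\langle B\rangle=\curl\dv\langle w\otimes w\rangle$. By \eqref{lin} and $\cN(U)=0$, the first two terms of \eqref{residual} add up to the Laplacian of the defect in the first line of \eqref{system}. The third term is a multiple of the defect in the second line.

The square bracket becomes the defect in the third line after two replacements. First we replace $H$ by $h$. We have $H-h\preceq\tau^N$. Since $\nabla U$ and $D\nabla\phi$ are $\preceq1$, the operator $[D,E]$ has coefficients $\preceq1$. Together with $Dh\preceq1$, this gives $D(H-h)\preceq\tau^{N-1}$.

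Second, we replace $(-\Delta)^\theta h^\phi$ by $\eps^{-2\theta}(Qh)^\phi$. Let $f=f_n(s,y)e^{in\xi}$, $n\ne0$, be one of the harmonics of $h$. Then $(Ef)^\phi=Yf^\phi$, where $Y=-\eps^2n^{-2}\Delta-1$ is a multiplier with values in $[-1,\infty)$. On this half-line,
\[
\Big|(1+r)^\theta-\sum_{j=0}^{N-1}\binom\theta j r^j\Big|\ls|r|^N .
\]
Sobolev's inequality and Plancherel's theorem now yield
\[
\big\|\eps^{2\theta}(-\Delta)^\theta f^\phi-(Qf)^\phi\big\|\ls\big\|(E^Nf)^\phi\big\|_{H^2}\ls\mu\eps^{-2}\tau^N(\log\lambda)^C .
\]
Combining these bounds with \eqref{small} and \eqref{picard}, we find
\[
\|\cE\|\ls\mu\eps^{-3}\tau^{N-1}(\log\lambda)^C\ls\lambda^2\eta^{-2M}\le\lambda^{-12}.
\]
Since $\eps^{-1}H^\phi=\Delta(\eps g^\phi)$, this proves \eqref{w3}.
\end{proof}

\section{Perturbation}

We divide $[0,3M\tau]$ into $3M$ \emph{stages} of length $\tau$ and use one wave in each. In the original time variable a stage has length $\ell$. Choose
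\begin{equation}\label{cells}
\delta\in[2\lp^{\beta-1},3\lp^{\beta-1}]\ \text{ with }\ \ell/\delta\in\Z,\qquad n=\lceil\rho^{2\beta_+}\eta^7\rceil .
\end{equation}
The ratio $\ell/\delta$ is comparable to $\eta^{-1}\rho^{1-\beta}$, so \eqref{gamma} gives $4n\delta\le\ell$. This is where $\beta<1/3$ is needed.

On each stage, take a cutoff $\chi$ that vanishes near the endpoints and equals $1$ outside the first and last subintervals of length $n\delta$ in the variable $t$. We can arrange that
\begin{equation}\label{chi}
|\partial_t\chi|\le2(n\delta)^{-1},\qquad \int\chi^2\,ds\ge\tau/2 .
\end{equation}

Let $k_1=(1,0)$, $k_2=\frac15(3,4)$, $k_3=\frac15(3,-4)$ and $\mathsf e_j=k_j^\perp\otimes k_j^\perp$. These three matrices form a basis of the symmetric matrices, and
\begin{equation}\label{geom}
\mathrm{Id}=\tfrac7{16}\mathsf e_1+\tfrac{25}{32}\mathsf e_2+\tfrac{25}{32}\mathsf e_3 .
\end{equation}

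\begin{lem}\label{lem:round}
Suppose that three consecutive stages begin at $s_0$, and that $\zeta(s_0)\preceq a^2\tau$ has zero mean, where $a\le1$. Then Proposition \ref{prop:wave} can be applied on these stages in turn, with $\zeta$ continuous in time, so that $\zeta(s_0+3\tau)\preceq a^2\tau^2$.
\end{lem}

\begin{proof}
Let $q=\Delta^{-1}\nabla^\perp\zeta(s_0)$ and $R=\nabla q+(\nabla q)^T$. Then $\cT R=\zeta(s_0)$ and $R\preceq a^2\tau$. By \eqref{geom}, for a large absolute constant $C$ we can write
\[
R+C(\|R\|+a^2\tau)\,\mathrm{Id}=\sum_{j=1}^3r_j^2\,\mathsf e_j\qquad\text{with }r_j\ge a\tau^{1/2}.
\]
The lower bound and $r_j^2\preceq a^2\tau$ imply $r_j\preceq a\tau^{1/2}$. Extend $r_j$ in time by $Dr_j=0$.

On the $j$-th stage, whose cutoff we call $\chi_j$, use $k=k_j$ and $b=r_j(\int\chi_j^2\,ds)^{-1/2}$. Then $b\preceq a$ by \eqref{chi}, and \eqref{w1} allows us to start the next stage. Define
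\[
\zeta^*=\sum_{j=1}^3c_j(s)\,\cT(r_j^2\mathsf e_j),\qquad c_j(s)=\int_s^\infty\chi_j^2\Big/\int\chi_j^2 .
\]
Since $\cT$ annihilates constants, $\zeta^*(s_0)=\zeta(s_0)$. Also $\zeta^*(s_0+3\tau)=0$. By \eqref{w2} and the commutator bound of Lemma \ref{lem:calc}, $D(\zeta-\zeta^*)\preceq a^2\tau$. Hence $\zeta-\zeta^*\preceq a^2\tau^2$.
\end{proof}

We take $\zeta(0)$ to be $\psi[Sv^--Sv^+]$ in the rescaled units. By \eqref{J2} and Bernstein's inequality,
\[
\zeta(0)\preceq\mu^2\lambda^{\beta-1}J(\lambda)=a_0^2\tau,\qquad\text{where } a_0=\rho^{-\beta_+}\eta^{-1}.
\]
Apply Lemma \ref{lem:round} $M$ times, with $a=a_0,\ a_0\tau^{1/2},\ a_0\tau,\dots$ in turn. This defines a field $\tilde v$ on $[0,3M\tau]$ that is continuous in time and smooth on each stage. At the final time, $\zeta\preceq\tau^M\le\lambda^{-7}$.

\section{Estimates on the Perturbation and the New Jumps}\label{sec:jumps}

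We return to the variables $(t,x)$. By construction,
\begin{equation}\label{ends}
\tilde v(0)=Sv^-,\qquad \|\psi[\tilde v-U](T_*)\|\le\lambda^{-6}.
\end{equation}
On each stage the wave has stream function $\chi\Psi$, where $\Psi=\lambda^{1-\beta}\mu^{-2}\eps g^\phi$. Its amplitude, and that of the slow correction $\nabla^\perp\zeta$, is bounded up to logarithms by
\[
\lambda^{1-\beta}\mu^{-1}a_0\ls\eta^{-2}\lp^{-\beta}.
\]
Each derivative costs at most $\lp$, again up to logarithms. Also $\lambda^{1-\beta}\le\eta^{-2}\lp^{1-\beta}$. Therefore \eqref{Ubound}, \eqref{w1} and \eqref{w3} give
\begin{gather}
\|\Psi\|\ls\eta^{-3/2}\lp^{-1-\beta},\qquad \|\tilde v-U\|\ls\eta^{-3/2}\lp^{-\beta},\qquad
\|\nabla^{m+1}\tilde v\|\le C_m\eta^{-3/2}\lp^{1-\beta+m},\label{size}\\
\|\cN(\tilde v)-\partial_t\chi\,\Delta\Psi\|\le\lambda^{2(1-\beta)}\lambda^{-11}\le\lambda^{-7}.\label{res}
\end{gather}

Divide $[0,T_*)$ into \emph{cells} $[i\delta,(i+1)\delta)$. On each cell, let $\bar v$ be the smooth solution with $\bar v(i\delta)=\tilde v(i\delta)$. Outside $[0,T_*)$, let $\bar v=v$. Lemma \ref{lem:exact} applies on each cell with $\kappa=\lp$ and $\Omega=C\eta^{-3/2}\lp^{1-\beta}$. It gives, on $[0,T_*)$,
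\begin{equation}\label{newsize}
\|\nabla^m\omega[\bar v]\|\le C_m\eta^{-3/2}\lp^{1-\beta+m},\qquad \|\nabla\bar v\|\ls\eta^{-4/3}\lp^{1-\beta}.
\end{equation}
This proves \eqref{high}. Together with \eqref{Ubound} and the hypothesis on $v^-$, it shows that \eqref{J1} holds at every new jump, for any frequency that is at least $\lp$.

Call the first $n$ and the last $n$ cells of each stage \emph{active}. On all other cells $\partial_t\chi=0$. Lemma \ref{lem:stab}, \eqref{chi}, \eqref{size} and \eqref{res} show that
\begin{equation}\label{newjump}
\|\psi[\bar v-\tilde v]\|\le\begin{cases}\frac12n^{-1}\lp^{-1-\beta}&\text{on active cells},\\ 2\lambda^{-6}&\text{on the other cells}.\end{cases}
\end{equation}
On the other hand, \eqref{param} gives $J(\lp)\gtrsim\lp^{-1-\beta}\rho^{-2\beta_+}\eta^{-6}$. Hence, for large $\lambda$,
\begin{equation}\label{Jnew}
\lambda^{-3}\le n^{-1}\lp^{-1-\beta}\le J(\lp),\qquad \lambda^{-3}\le J(\lambda^2).
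\end{equation}

Assign the frequency $\lp$ to the jump at $t=0$ and to the jump at the end of each active cell. Assign the frequency $\lambda^2$ to the jump at the end of every other cell. Then \eqref{J2} follows from \eqref{newjump} and \eqref{Jnew}. At $t=0$ we use \eqref{mollerr} instead of \eqref{newjump}. At $t=T_*$, which ends an active cell, we also use \eqref{ends} and \eqref{Uv}. The new windows have length at most $\delta/2$. So they are disjoint and lie in $[0,T_*+\delta]\subset W$, and $\bar v$ is a broken solution.

There are $6Mn$ active cells, and at most $\rho^2$ cells in all. For $\alpha\ge2\beta_++8\gamma$ we get
\[
\lambda^\alpha\sum_i\lambda_i^{-\alpha}\le(6Mn+1)\rho^{-\alpha}+\rho^2\lambda^{-\alpha}\ls\eta^{-1}+\rho^{-6},
\]
which proves \eqref{count}.

It remains to prove \eqref{incr}. Apply $\|\nabla f\|^2\ls\|f\|\,\|\nabla^2f\|$ to the stream functions in \eqref{newjump} and \eqref{Uv}. This gives
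\[
\|\bar v-\tilde v\|+\|U-v\|\ls n^{-1/2}\lp^{-\beta}\le\eta^{-3}\lp^{-\beta}.
\]
With \eqref{Uv}, \eqref{size} and \eqref{newsize}, we obtain $\|\nabla^j(\bar v-v)\|\ls\eta^{-4/3}\lp^{j-\beta}$ for $j=0,1$. Interpolation gives the first bound in \eqref{incr}. The second follows from \eqref{Uv}, \eqref{newjump} and
\[
\|\psi[\tilde v-U]\|\ls J(\lambda)(\log\lambda)^C+\|\Psi\|\ls\eta^{-3/2}\lambda^{-1-\beta}.
\]
Lemma \ref{lem:iter} is proved. \qed

\appendix

\section{Uniqueness and the Energy Equality}

Here we prove Theorem \ref{thm:sharp}(b) and Corollary \ref{cor:energy}(b). Let $S_j$ be the usual smooth Fourier cutoffs, with symbol $1$ up to frequency $2^j$ and $0$ beyond $2^{j+1}$. Let $\Delta_j=S_j-S_{j-1}$. For a velocity field $w$ and $0\le\sigma<1$, put
\[
e_j=\|S_jw\|_{L^2},\qquad a_j=\sum_{l\ge0}\min\{1,2^{l-j}\}\|\Delta_lw\|_{L^2},\qquad b_j=2^{-j\sigma}\|w\|_{C^\sigma}.
\]
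When $\sigma=0$, it is enough that $w$ be bounded. When $\sigma>0$, we have $a_j\ls b_j$.

Let $k_j$ be the kernel of $S_j$ on $\R^2$, and let $\delta_hw=w(\cdot-h)-w$. As in \cite{CET},
\[
S_j(w\otimes w)-S_jw\otimes S_jw=\int k_j(h)\,\delta_hw\otimes\delta_hw\,dh-(w-S_jw)\otimes(w-S_jw).
\]
Since $\|\delta_hw\|_{L^2}\ls(1+2^j|h|)a_j$, the right side is $O(a_jb_j)$ in $L^2$. Consequently the energy flux satisfies
\begin{equation}\label{flux}
\Big|\int S_j(w\otimes w):\nabla S_jw\,dx\Big|\ls2^jb_ja_j\min\{a_j,e_j\}.
\end{equation}
With $x_l=2^{\theta l}\|\Delta_lw\|_{L^2_{t,x}}$, we also have
\begin{equation}\label{conv}
2^{\theta j}\|a_j\|_{L^2_t}\le\sum_l2^{-\min\{\theta,1-\theta\}|j-l|}x_l .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:energy}(b)]
Take $w=v$ and $\sigma=\beta$. Since $1-\beta\le2\theta$, the flux is $O(2^{2\theta j}a_j^2)$. This tends to zero in $L^1_t$ by \eqref{conv}, because $(x_l)\in\ell^2$. Now let $j\to\infty$ in the energy identity for $S_jv$.
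\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(b)]
Let $u$ be the smooth solution, let $v\in L^p_tC^\sigma_x$ be a weak solution with the same datum, and put $w=v-u$. Then, up to a gradient,
\[
\partial_tw+v\cdot\nabla w+w\cdot\nabla u+\nu(-\Delta)^\theta w=0 .
\]
Each $S_jw$ is absolutely continuous in time and vanishes at $t=0$. Constants may now depend on $u,v,\nu,T$.

\emph{Case 1: $\theta\ge1/2$.} Let $m=1+\|v\|_{C^\sigma}$ and $Y=\|w\|_{L^2}$. Both belong to $L^p_t$. We have $\|\Delta_j(v\otimes w)-v\otimes\Delta_jw\|_{L^2}\ls2^{-j\sigma}mY$. Testing the equation with $\Delta_j^2w$ therefore gives
\[
\frac{d}{dt}\|\Delta_jw\|_{L^2}+c\,2^{2\theta j}\|\Delta_jw\|_{L^2}\ls2^{j(1-\sigma)}mY .
\]
Integrate in time and sum over $j$ to obtain
\[
Y(t)\ls\int_0^t(t-s)^{-\frac{1-\sigma}{2\theta}}m(s)Y(s)\,ds .
\]
The condition $\sigma>\sigma_*$ says that the kernel lies in $L^{p'}(0,T)$. Since $p\ge2$, Young's inequality shows that the right side defines a contraction of $L^p$ on intervals of a fixed small length. Hence $Y=0$ on one such interval after another.

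In the remaining cases $\sigma>0$. Test the equation with $S_j^2w$. Since $[u\cdot\nabla,S_j]$ is bounded on $L^2$ uniformly in $j$, the terms containing $u$ are $O(\|w\|_{L^2}e_j)=O(e_j^2+b_j^2)$. By \eqref{flux},
\begin{equation}\label{relative}
\frac{d}{dt}e_j^2+2\nu\|S_jw\|_{\dot H^\theta}^2\ls e_j^2+b_j^2+2^jb_ja_j\min\{a_j,e_j\}.
\end{equation}

\emph{Case 2: $2\le p\le3$ and $\sigma>1/p$.} The last term in \eqref{relative} is
\[
\ls2^jb_j^pe_j^{3-p}\le2^jb_j^p(1+e_j^2).
\]
Since $\int2^jb_j^p\,dt\to0$, Gronwall's lemma gives $\sup_te_j\to0$. So $w=0$. Taking $p=3$ also covers the regime $\theta\le1/3$, $p>3$.

\emph{Case 3: $1/3<\theta<1/2$ and $p>3$.} For $\kappa>0$,
\[
2^jb_ja_j^2\le\kappa\,2^{2\theta j}a_j^2+C\,2^jb_j^3\,\mathbf 1_{\{b_j>\kappa2^{(2\theta-1)j}\}} .
\]
If $p<\infty$, the time integral of the last term is at most
\[
C_\kappa2^{j(1+(p-3)(1-2\theta)-p\sigma)}=C_\kappa2^{-jp(\sigma-\sigma_*)}.
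\]
If $p=\infty$, this term vanishes for large $j$. Thus \eqref{relative}, Gronwall's lemma and \eqref{conv} give
\begin{equation}\label{discrete}
\sup_te_j+x_{j-1}\le C\sqrt\kappa\sum_l2^{-\theta|j-l|}x_l+\epsilon_j\qquad(j\ge1),
\end{equation}
where $C$ does not depend on $\kappa$, and $\epsilon_j\to0$ for fixed $\kappa$.

Choose $\theta'$ with $\max\{0,\theta-\sigma\}<\theta'<\theta$. Since $x_l\ls2^{(\theta-\sigma)l}$, the numbers $y_i=\sup_l2^{-\theta'|l-i|}x_l$ are finite. The sum in \eqref{discrete} is $\ls2^{\theta'|j-i|}y_i$. Therefore
\[
y_i\le C\sqrt\kappa\,y_i+C\sup_j2^{-\theta'|j-i|}\epsilon_j .
\]
For small $\kappa$ this forces $y_i\to0$. Then \eqref{discrete} gives $\sup_te_j\to0$, and again $w=0$.
\end{proof}

\end{document}
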